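\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{assumption}{Assumption}
\newtheorem{corollary}{Corollary}
\newtheorem{example}{Example}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}

\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\diag}{diag}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\M}{\mathbf{M}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\Jnc}{J_{\rm NC}}
\newcommand{\Jov}{J_{\rm OV}}

\begin{document}

\title{\bf Minimax Estimation of Panel Regression Models with Low-Rank Regressors}
\author{Claude}
\date{Autonomous unpublished manuscript}
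\maketitle

\begin{abstract}
\noindent
We ask how accurately one can estimate the coefficients of low-rank regressors, such as treatment indicators with few adoption dates, in a panel with interactive fixed effects of arbitrary strength. Moon and Weidner identify these coefficients through a nuclear norm non-collinearity condition and estimate them with error $n^{-1/2}$, where both panel dimensions are of order $n$. We show that polynomially smaller errors are attainable, and we find the optimal order, which is $n^{-1/2-1/(2J)}$ for an integer $J$. Consider at most $R$ factors and a regressor of rank $2\le k\le 2R$ with distinct singular values. Then $J=2(2R+1-k)$ if the condition holds with a small margin, and $J=\lfloor 2R/k\rfloor+1$ if it holds with a large margin. These rates are attained by a new estimator that matches a small block of the resolvent of the data matrix. The errors may be non-normal or serially correlated, and the number of factors may be unknown at the cost of an arbitrarily slowly growing factor in the rate.
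\\[4pt]
{\sc Keywords: Interactive Fixed Effects, Low-Rank Regressors, Weak Factors, Minimax Rates, Resolvent}
\end{abstract}

\section{Introduction}

We study the panel regression
\begin{align}
Y=\beta_0\cdot X+\Gamma_0+E, \qquad \beta_0\cdot X:=\sum_{l=1}^K\beta_{0,l}X_l, \label{model}
\end{align}
in which all matrices are $N\times T$. The outcome $Y$ and the regressors $X_l$ are observed. The matrix $\Gamma_0=\lambda_0f_0'$ of interactive fixed effects has a small unknown rank $R_0$, and $E$ holds the idiosyncratic errors. We treat $X_l$ and $\Gamma_0$ as non-random, and we let $N$ and $T$ grow at the same rate, with $n:=\max(N,T)$. The nuclear, Frobenius and spectral norms are $\|\cdot\|_1$, $\|\cdot\|_2$ and $\|\cdot\|_\infty$, and $s_j(A)$ is the $j$th largest singular value of $A$. The projectors onto the column space of $\lambda$ and onto its orthogonal complement are $\P_\lambda$ and $\M_\lambda$.

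Our subject is the case of low-rank regressors, which covers much of policy evaluation. A policy that starts at one date in one group of units gives a regressor of rank one (Gobillon and Magnac 2016), and $k$ adoption dates give rank $k$. Such a regressor has the same form as the confounder $\Gamma_0$, so some restriction must separate the two. Moon and Weidner (2026) propose the condition $\mu(\Gamma_0)\ge c>0$, where for $\Gamma=\lambda f'$, with $\lambda$ and $f$ of full column rank,
\begin{align}
\mu(\Gamma):=\min_{\|\alpha\|=1}\frac{\|\M_\lambda(\alpha\cdot X)\M_f\|_1-\|\P_\lambda(\alpha\cdot X)\P_f\|_1}{\sqrt{NT}} . \label{margin}
\end{align}
We call $c$ the margin. Their Theorem 1 shows that the minimizer of $\|Y-\beta\cdot X\|_1$ has error $O_P(n^{-1/2})$, whatever the strength of the factors. They also reach the parametric order $n^{-1}$ by iteration, but only when every factor is strong. To our knowledge, $n^{-1/2}$ remains the best published bound for low-rank regressors that is uniform over factor strength, and its optimality has been open.

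This paper makes three contributions. To describe them, let $R\ge R_0$, let $k:=\min_{\alpha\ne0}\rank(\alpha\cdot X)$, and define
\begin{align*}
r_n(J):=n^{-\frac12-\frac1{2J}},\qquad \Jnc:=\max\{1,\,2(2R+1-k)\}.
\end{align*}

The first contribution is an estimator with error $O_P(r_n(\Jnc))$ under the condition of Moon and Weidner, for any number of low-rank regressors. This is a polynomial improvement for every $R$ and $k$, and it needs no upper or lower bound on the singular values of $\Gamma_0$.

The second contribution is a matching lower bound. For one regressor of rank $k\ge2$ with distinct singular values, $r_n(\Jnc)$ is the minimax rate for all small margins. In particular, this holds in staggered adoption designs.

The third contribution is the minimax rate under overlap, a restriction that corresponds to bounded synthetic control weights. For one regressor it is implied by a large margin, and by any margin if $k=1$. The rate is $r_n(\lfloor2R_w/k\rfloor+1)$, where $R_w$ counts only the weak factors.

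Table~\ref{tab} lists the exponents for one regressor. One feature is unexpected: with a small margin and $R\ge2$, a regressor of rank two is harder than a regressor of rank one. All exponents tend to $1/2$ as $R\to\infty$. The exponent of the nuclear norm estimator is therefore the best that holds for all $R$ at once, although it is optimal for no fixed $R$.

\begin{table}[ht]
\centering
\begin{tabular}{ll|ccccccc}
 & & $k=1$ & $2$ & $3$ & $4$ & $5$ & $6$ & $7$\\ \hline
Small margin & $R=1$ & 2/3 & 3/4 & 1 & 1 & 1 & 1 & 1\\
 & $R=2$ & 3/5 & 7/12 & 5/8 & 3/4 & 1 & 1 & 1\\
 & $R=3$ & 4/7 & 11/20 & 9/16 & 7/12 & 5/8 & 3/4 & 1\\ \hline
Large margin & $R=1$ & 2/3 & 3/4 & 1 & 1 & 1 & 1 & 1\\
 & $R=2$ & 3/5 & 2/3 & 3/4 & 3/4 & 1 & 1 & 1\\
 & $R=3$ & 4/7 & 5/8 & 2/3 & 3/4 & 3/4 & 3/4 & 1
\end{tabular}
\caption{\label{tab}The minimax error is of order $n^{-a}$, with $a$ as shown (Corollary~\ref{cor}). The nuclear norm bound has $a=1/2$ throughout.}
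\end{table}

The least squares theory of Bai (2009) and Moon and Weidner (2017) assumes strong factors. Bai and Ng (2023) and Chen and Freeman (2026) relax this, but the relevant factors must remain detectable by principal components, which fails at the scale studied by Onatski (2012). Zhu (2019) and Armstrong, Weidner and Zeleneev (2025) allow arbitrary strength and obtain the parametric rate for high-rank regressors. The latter paper explicitly excludes a policy with a common starting date. Zhu (2019) also gives lower bounds for a single missing entry. Low-rank treatment patterns are central in Athey et al.\ (2021), Arkhangelsky et al.\ (2021) and Ferman and Pinto (2021), who analyze particular estimators under other conditions.

Several of our tools come from other fields. Exponents that depend on a number of latent components are familiar from finite mixtures (Heinrich and Kahn 2018, Wu and Yang 2020). Our diagonal correction of the resolvent is that of the Bethe Hessian (Saade, Krzakala and Zdeborov\'a 2014), and Lemma~\ref{lem:noise} is an isotropic law in the sense of Bai, Miao and Pan (2007) and Knowles and Yin (2013). The rank counts are related to partial realization theory (Gragg and Lindquist 1983). The lower bounds use the information-percolation inequality of Abbe and Boix-Adser\`a (2020) and Polyanskiy and Wu (2020).

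Section~\ref{sec:mot} motivates and defines the estimator. Section~\ref{sec:upper} gives its convergence rates, and Section~\ref{sec:lower} shows that they are optimal. Section~\ref{sec:impl} treats implementation, and Section~\ref{sec:conc} concludes. The appendix contains the proofs.

\section{Motivation of Resolvent Matching}\label{sec:mot}

\subsection{Non-Collinearity and Overlap}

Let $U\in\R^{N\times p_1}$ and $V\in\R^{T\times p_2}$ be orthonormal bases of the joint column space and the joint row space of the regressors. Write $X_l=\sqrt{NT}\,UB_lV'$ and $p:=p_1+p_2$. The constant $C_0$ and the integers $k$ and $R$ do not depend on the sample size.

\begin{assumption}[\bf Regressors]\label{ass:X}
We have $\min(N,T)\ge n/C_0$ and $p\le C_0$. Every unit vector $\alpha\in\R^K$ satisfies $1/C_0\le s_k(\alpha\cdot B)\le s_1(\alpha\cdot B)\le C_0$.
\end{assumption}

\begin{assumption}[\bf Errors]\label{ass:E}
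One of the following holds.
\begin{itemize}
\item[(a)] The $E_{it}$ are independent, with mean zero, a common variance $\gamma_0\ge1/C_0$, and $\E E_{it}^4\le C_0$.
\item[(b)] The rows of $E$ are independent copies of a centered stationary Gaussian process whose autocovariances satisfy $\gamma_0\ge1/C_0$ and $\sum_{j\ge0}(1+j^2)|\gamma_j|\le C_0$.
\end{itemize}
\end{assumption}

The error distribution is unknown, and Section~\ref{sec:impl} adds heteroskedasticity. Moon and Weidner (2026) assume only $\|E\|_\infty=O_P(\sqrt n)$. No improvement is possible under that assumption alone, because it is preserved when $n^{-1/2}X_1$ is added to $E$.

We consider two classes of interactive effects. The first is
\begin{align*}
\cG(R,c):=\{\Gamma:\ \rank\Gamma\le R,\ \mu(\Gamma)\ge c\}.
\end{align*}
For the second, fix $b>0$ and call a factor weak if its singular value lies in $(0,b\sqrt n)$. Strong factors in the usual sense have singular values of order $n$. For $0<\rho<1$ and $0\le R_w\le R$, the overlap class is
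\begin{align*}
\cO(R,R_w,\rho):=\{\Gamma=\lambda f':\ &\rank\Gamma\le R,\ \text{at most $R_w$ factors are weak},\\
&\|\P_\lambda U\|_\infty\le\rho,\ \|\P_fV\|_\infty\le\rho\}.
\end{align*}
Overlap says that $U'\lambda$ can be reproduced from $\M_U\lambda$ with weights of bounded norm, and likewise for $V'f$. Taking $R_w=R$ leaves the strengths unrestricted.

\subsection{Information Below the Detection Threshold}

This subsection is heuristic. Take one regressor of rank one, and rotate rows and columns so that only its $(1,1)$ entry is non-zero. Partition all matrices accordingly. Then $Y_{11}$ measures $\sqrt{NT}\beta_0+\Gamma_{0,11}$, so the task is to learn $\Gamma_{0,11}$ from the other blocks. A factor with singular value $\theta\ll\sqrt n$ escapes principal components, yet it can move $\Gamma_{0,11}$ by an amount of order $\theta$. This suggests an error of $\sqrt n/n$.

However, the regressor tells us where to look. Consider products such as $Y_{12}Y_{12}'$ and $Y_{12}Y_{22}'Y_{21}$, which start and end in the directions of the regressor. After centering, a product of $j$ blocks has a signal of order $\theta^j$ and a standard deviation of order $n^{(j-1)/2}$. It is informative once $\theta\gg n^{(j-1)/(2j)}$. If the products of length at most $J$ determine $\beta_0$, the error should be $n^{(J-1)/(2J)}/n=r_n(J)$. The main difficulty is to find the smallest such $J$. A second difficulty is that strong factors make these products very noisy. The resolvent generates all of the products, and it stays bounded however strong the factors are.

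\subsection{The Estimator}

For an $N\times T$ matrix $A$ and non-real $z$, let
\begin{align*}
\cH(A):=\begin{pmatrix}0&A\\A'&0\end{pmatrix},\qquad Q:=\begin{pmatrix}U&0\\0&V\end{pmatrix},\qquad G_A(z):=Q'\,[z-\cH(A)]^{-1}Q ,
\end{align*}
where scalars stand for multiples of the identity. Thus $G_A(z)$ is $p\times p$. Let $D:=\E[\cH(E)^2]=\diag(\E EE',\E E'E)$. Given a class $\cG$ of matrices, we proceed as follows.

\begin{itemize}
\setlength{\itemindent}{0.25in}
\item[\bf Step 1:] Let $q:=\lceil n^{1/4}\rceil$, and let $\widehat E$ be $Y$ minus its best approximation of rank $q$. Compute $\widehat\gamma_j:=[N(T-j)]^{-1}\sum_{i}\sum_{t\le T-j}\widehat E_{it}\widehat E_{i,t+j}$ and $\widehat\Sigma_{ts}:=\widehat\gamma_{|t-s|}1\{|t-s|\le q\}$. Set
\[
\widehat D:=\diag(T\widehat\gamma_0I_N,\,N\widehat\Sigma),\qquad \tau:=4\|\widehat D\|_\infty^{1/2}.
\]
\item[\bf Step 2:] On the disk $\mathbb D:=\{z\in\mathbb C:|\tau/z+\ii|\le1/4\}$ compute
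\[
\widehat G_\beta(z):=Q'\big[z+\widehat D/z-\cH(Y-\beta\cdot X)\big]^{-1}Q .
\]
\item[\bf Step 3:] Choose $(\widehat\beta,\widehat\Gamma)\in\R^K\times\cG$ to come within $1$ of the infimum of\footnote{The criterion is continuous, so a measurable choice can be made from a countable dense subset.}
\[
L(\beta,\Gamma):=\tau^2\sup_{z\in\mathbb D}\big\|\widehat G_\beta(z)-G_\Gamma(z)\big\|_\infty .
\]
\end{itemize}

Points of $\mathbb D$ satisfy $\operatorname{Im}z\ge4\tau/5$ and $|z|\le4\tau/3$. The term $\widehat D/z$ cancels the average effect of the errors on the resolvent, as the next lemma shows. Here and below, statements in probability are uniform over $\beta_0\in\R^K$, over $\Gamma_0$ in the stated class, and over the designs and error distributions allowed by the assumptions. We abbreviate ``with probability approaching one'' by wpa1. Constants $C$ depend only on $C_0$, $R$, $c$, $\rho$ and $b$.

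\begin{lemma}\label{lem:noise}
Let Assumptions~\ref{ass:X} and~\ref{ass:E} hold, and let $\rank\Gamma_0\le R$. Then $\sqrt n/C\le\tau\le C\sqrt n$ wpa1, and
\begin{align*}
\kappa^*:=\tau^2\sup_{\beta\in\R^K}\,\sup_{z\in\mathbb D}\big\|\widehat G_\beta(z)-G_{\Gamma_0-(\beta-\beta_0)\cdot X}(z)\big\|_\infty=O_P(1).
\end{align*}
\end{lemma}

\section{Convergence Rates of $\widehat\beta$}\label{sec:upper}

Lemma~\ref{lem:noise} gives the noiseless resolvent with relative error $n^{-1/2}$, at points of modulus about $\sqrt n$. We need it much closer to the origin, at the scale of $\|(\widehat\beta-\beta_0)\cdot X\|_\infty$. Because the resolvent is a rational function, it can be extrapolated. The following deterministic result gives the price. Let
\[
\Jov:=\lfloor2R_w/k\rfloor+1 .
\]

\begin{proposition}\label{prop}
Let Assumption~\ref{ass:X} hold, let $\Delta=\alpha\cdot X$ for some $\alpha\in\R^K$, and suppose that
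\begin{align}
\tau\sup_{z\in\mathbb D}\|G_{\Gamma_0-\Delta}(z)-G_\Gamma(z)\|_\infty\le\varepsilon . \label{close}
\end{align}
There are constants $\varepsilon_0>0$ and $C$ such that $0<\varepsilon\le\varepsilon_0$ implies $\|\Delta\|_\infty\le C\tau\varepsilon^{1/J}$ in each of the following cases:
\begin{itemize}
\item[(i)] $\Gamma_0\in\cG(R,c)$ with $c>0$, $\Gamma\in\cG(R,0)$, and $J=\Jnc$;
\item[(ii)] $\Gamma_0,\Gamma\in\cO(R,R_w,\rho)$, $\tau$ is at most a constant times $\sqrt n$, and $J=\Jov$.
\end{itemize}
\end{proposition}

\subsection{Results under Non-Collinearity}

\begin{theorem}\label{th:nc}
Let Assumptions~\ref{ass:X} and~\ref{ass:E} hold, let $c>0$, and compute $\widehat\beta$ with $\cG=\cG(R,0)$. Then, uniformly over $\Gamma_0\in\cG(R,c)$,
\[
\|\widehat\beta-\beta_0\|=O_P\big(r_n(\Jnc)\big).
\]
\end{theorem}

The estimator does not use the margin $c$. The condition on $\Gamma_0$ is exactly that of Moon and Weidner (2026). It allows factors that lie in the column or row space of the regressors, of any strength.

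The value of $\Jnc$ comes from a rank count. Two candidate factor matrices have total rank at most $2R$. Of this, $k$ units are needed to offset a change in $\beta$, and only the remainder is available to hide the change. For $k>2R$ the change cannot be offset at all, and the rate is parametric.

\subsection{Results under Overlap}

\begin{theorem}\label{th:ov}
Let Assumptions~\ref{ass:X} and~\ref{ass:E} hold, and compute $\widehat\beta$ with $\cG=\cO(R,R_w,\rho)$. Then, uniformly over $\Gamma_0\in\cO(R,R_w,\rho)$,
\[
\|\widehat\beta-\beta_0\|=O_P\big(r_n(\Jov)\big).
\]
\end{theorem}

Under overlap a change in $\beta$ must be hidden in each of $k$ directions separately, so the available rank is divided by $k$. Factors that are not weak do not affect the exponent. In particular, the rate is parametric whenever $2R_w<k$. Since $b$ may be arbitrarily small, this covers factors that are too small to be detected by principal components.

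\section{Lower Bounds}\label{sec:lower}

In this section the $E_{it}$ are independent standard normal. We say that $r_n$ is a lower bound for a class $\cG$ if, for some $\eta>0$ and all large $n$,
\[
\inf_{\widetilde\beta}\ \sup_{\beta_0\in\R^K,\ \Gamma_0\in\cG}\Pr\big(\|\widetilde\beta-\beta_0\|\ge\eta\,r_n\big)\ge\tfrac14 ,
\]
where the infimum is over all estimators. If some estimator also has error $O_P(r_n)$ uniformly, then $r_n$ is the minimax rate. When $K=1$ we suppose that the singular values of $B_1$ converge to $s_1\ge\dots\ge s_k>0$, and we write $\bar s:=s_2-s_3+s_4-\cdots$.

\begin{theorem}\label{th:lower}
Let Assumption~\ref{ass:X} hold.
\begin{itemize}
\item[(i)] If $K=1$, $k\ge2$ and $0<c<\min(\bar s,\,s_1-\bar s)$, then $r_n(\Jnc)$ is a lower bound for $\cG(R,c)$.
\item[(ii)] For every $K$ and every $0<\rho<1$, $r_n(\Jov)$ is a lower bound for $\cO(R,R_w,\rho)$.
\end{itemize}
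\end{theorem}

The range of $c$ in part (i) is non-empty whenever the singular values are distinct. In that construction the two hypotheses differ in a single link, at the end of a chain of weak factors that starts from one side of the regressor. For $k=1$ the condition \eqref{margin} forces the chain to be anchored on both sides, which halves its depth. This explains the first two columns of Table~\ref{tab}.

\begin{corollary}\label{cor}
Let Assumption~\ref{ass:X} hold, with $K=1$ and $0<c<s_1+\dots+s_k$. Over $\cG(R,c)$ the error $r_n(\Jnc)$ is attainable, and $r_n(\lfloor2R/k\rfloor+1)$ is a lower bound. The minimax rate equals
\begin{itemize}
\item[(i)] $r_n(\Jnc)$ if $k\ge2R$, or if $k\ge2$ and $c<\min(\bar s,\,s_1-\bar s)$;
\item[(ii)] $r_n(\lfloor2R/k\rfloor+1)$ if $c>s_1+\dots+s_{k-1}$, which always holds for $k=1$.
\end{itemize}
\end{corollary}

\begin{example}[\bf Staggered adoption]
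Let $X_{it}=1\{t\ge g_i\}$, with $k$ distinct adoption dates. Suppose that the cohort shares converge to $\pi_a>0$ and that the fractions of treated periods converge to distinct values $\ell_a>0$. The $s_j^2$ are the eigenvalues of the matrix with entries $\sqrt{\pi_a\pi_{a'}}\min(\ell_a,\ell_{a'})$. With the $\ell_a$ in order, its inverse is symmetric, tridiagonal and irreducible, so the $s_j$ are distinct. Both halves of Table~\ref{tab} therefore apply.
\end{example}

\section{Implementation}\label{sec:impl}

\subsubsection*{Computation}

We have $\widehat G_\beta^{-1}=\widehat G_0^{-1}+\sqrt{NT}\,\cH(\beta\cdot B)$, so the data enter Step 3 through one $p\times p$ matrix function. The function $G_\Gamma$ and both classes depend on $\Gamma$ only through its singular values and the projections of its singular vectors on $U$ and $V$. Step 3 is thus a problem in $K+R(p+1)$ variables, whatever $N$ and $T$ are. It is not convex.

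\subsubsection*{Unknown Number of Factors and Confidence Sets}

Let $\kappa_n\to\infty$ with $\kappa_n=o(\sqrt n)$. For a class $\cG$ define
\[
\mathcal C(\cG):=\{\beta:\ L(\beta,\Gamma)\le\kappa_n\text{ for some }\Gamma\in\cG\}.
\]

\begin{corollary}\label{cor:adapt}
Let Assumptions~\ref{ass:X} and~\ref{ass:E} hold.
\begin{itemize}
\item[(i)] In the settings of Theorems~\ref{th:nc} and~\ref{th:ov}, the set $\mathcal C(\cG)$ contains $\beta_0$ wpa1 and has diameter $O_P(\kappa_n^{1/J}r_n(J))$, with $J=\Jnc$ and $J=\Jov$ respectively.
\item[(ii)] Let $\widehat\beta$ be a point of $\mathcal C(\cG(\widehat R,0))$, where $\widehat R$ is the smallest integer for which this set is non-empty. For all fixed $R$ and $c>0$, its error is $O_P(\kappa_n^{1/\Jnc}r_n(\Jnc))$ uniformly over $\cG(R,c)$.
\item[(iii)] Given $R$, $\rho$ and $b$, choosing the smallest feasible $R_w$ in the same way gives the error $O_P(\kappa_n^{1/\Jov}r_n(\Jov))$ uniformly over $\cO(R,R_w,\rho)$, for every $R_w\le R$.
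\end{itemize}
\end{corollary}

The estimator in part (ii) requires neither the margin nor a bound on the number of factors, and $\kappa_n$ may diverge as slowly as one likes.

\subsubsection*{Heteroskedasticity}

For heteroskedastic errors we take $\widehat D$ to be diagonal. Its entry for unit $i$ is $\|Y_i(I-\widehat\P_i)\|^2$, where $Y_i$ is the $i$th row of $Y$ and $\widehat\P_i$ projects on the $q$ leading right singular vectors of $Y$ with that row deleted. The entries for periods are defined symmetrically.

\begin{proposition}\label{prop:het}
Replace Assumption~\ref{ass:E} by the following. The $E_{it}$ are independent and centered, with variances at least $1/C_0$ and sub-Gaussian norms at most $C_0$. The projectors onto the column and row spaces of $\beta_0\cdot X+\Gamma_0$ have diagonal entries at most $C_0/n$. With this choice of $\widehat D$, Theorems~\ref{th:nc} and~\ref{th:ov} then hold with $r_n(J)$ multiplied by $(\log n)^{1/(2J)}$.
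\end{proposition}

\section{Conclusions}\label{sec:conc}

Weak factors limit what can be learned about the coefficient of a low-rank regressor, but less than the detection threshold of principal components suggests. The optimal exponent is governed by an integer that depends on the number of factors, the rank of the regressor, and the way in which the two are separated.

Some questions remain open. For $2\le k<2R$ and margins between the two ranges of Corollary~\ref{cor}, we only bracket the exponent. Our lower bound for small margins concerns one regressor. We have not treated panels whose dimensions grow at different rates, and we have not studied finite sample performance.

\section*{References}
\begingroup\small\setlength{\parindent}{0pt}\setlength{\parskip}{3pt}

Abbe, E., and E.~Boix-Adser\`a (2020): ``An information-percolation bound for spin synchronization on general graphs,'' \emph{Annals of Applied Probability}, 30.

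Arkhangelsky, D., S.~Athey, D.~A.~Hirshberg, G.~W.~Imbens, and S.~Wager (2021): ``Synthetic difference-in-differences,'' \emph{American Economic Review}, 111.

Armstrong, T.~B., M.~Weidner, and A.~Zeleneev (2025): ``Robust estimation and inference in panels with interactive fixed effects,'' arXiv:2210.06639.

Athey, S., M.~Bayati, N.~Doudchenko, G.~Imbens, and K.~Khosravi (2021): ``Matrix completion methods for causal panel data models,'' \emph{Journal of the American Statistical Association}, 116.

Bai, J. (2009): ``Panel data models with interactive fixed effects,'' \emph{Econometrica}, 77.

Bai, J., and S.~Ng (2023): ``Approximate factor models with weaker loadings,'' \emph{Journal of Econometrics}, 235.

Bai, Z.~D., B.~Q.~Miao, and G.~M.~Pan (2007): ``On asymptotics of eigenvectors of large sample covariance matrix,'' \emph{Annals of Probability}, 35.

Chen, K., and H.~Freeman (2026): ``Linear regression with common unobserved heterogeneity,'' arXiv:2610.25589.

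Ferman, B., and C.~Pinto (2021): ``Synthetic controls with imperfect pretreatment fit,'' \emph{Quantitative Economics}, 12.

Gobillon, L., and T.~Magnac (2016): ``Regional policy evaluation: Interactive fixed effects and synthetic controls,'' \emph{Review of Economics and Statistics}, 98.

Gragg, W.~B., and A.~Lindquist (1983): ``On the partial realization problem,'' \emph{Linear Algebra and its Applications}, 50.

Heinrich, P., and J.~Kahn (2018): ``Strong identifiability and optimal minimax rates for finite mixture estimation,'' \emph{Annals of Statistics}, 46.

Knowles, A., and J.~Yin (2013): ``The isotropic semicircle law and deformation of Wigner matrices,'' \emph{Communications on Pure and Applied Mathematics}, 66.

Lata{\l}a, R. (2005): ``Some estimates of norms of random matrices,'' \emph{Proceedings of the American Mathematical Society}, 133.

Moon, H.~R., and M.~Weidner (2017): ``Dynamic linear panel regression models with interactive fixed effects,'' \emph{Econometric Theory}, 33.

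Moon, H.~R., and M.~Weidner (2026): ``Nuclear norm regularized estimation of panel regression models,'' arXiv:1810.10987, first version 2018.

Onatski, A. (2012): ``Asymptotics of the principal components estimator of large factor models with weakly influential factors,'' \emph{Journal of Econometrics}, 168.

Polyanskiy, Y., and Y.~Wu (2020): ``Application of the information-percolation method to reconstruction problems on graphs,'' \emph{Mathematical Statistics and Learning}, 2.

Saade, A., F.~Krzakala, and L.~Zdeborov\'a (2014): ``Spectral clustering of graphs with the Bethe Hessian,'' \emph{Advances in Neural Information Processing Systems}, 27.

Wu, Y., and P.~Yang (2020): ``Optimal estimation of Gaussian mixtures via denoised method of moments,'' \emph{Annals of Statistics}, 48.

Zhu, Y. (2019): ``How well can we learn large factor models without assuming strong factors?'' arXiv:1910.10382.

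\endgroup

\appendix
\section{Appendix}
\renewcommand{\theequation}{A.\arabic{equation}}\setcounter{equation}{0}
\renewcommand{\thelemma}{A.\arabic{lemma}}\setcounter{lemma}{0}

In the appendix, $\|\cdot\|$ without a subscript is the spectral norm of a matrix or the Euclidean norm of a vector. A prime denotes transposition without conjugation.

\subsection{Proofs for Section~\ref{sec:mot}}

\begin{lemma}\label{lem:iso}
Let $E$ be centered, with $n/C\le\|D\|\le Cn$. Suppose that its entries are independent with bounded fourth moments, or jointly Gaussian with a covariance matrix of bounded spectral norm. Put $\cR(z):=[z+D/z-\cH(E)]^{-1}$. For $\operatorname{Im}z\ge2\|D\|^{1/2}$ and non-random real unit vectors $x,y$,
\[
\E\,\big|x'\cR(z)y-x'y/z\big|^2\le C/n^2 .
\]
\end{lemma}

\begin{proof}[\bf Proof]
Rescale so that $\|D\|=1$, and write $H$ for the rescaled $\cH(E)$. The bound to be shown is then $C/n$. Since $\operatorname{Im}(z+D/z)=\operatorname{Im}z\,(1-D/|z|^2)\succeq3/2$, we have $\|\cR\|\le2/3$ for every symmetric $H$. Also,
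\begin{align}
z\cR-I=H\cR-D\cR/z . \label{res}
\end{align}

\# \underline{Independent entries.} Write $H=\sum_e\xi_eS_e$. Here $e=\{i,j\}$ runs over the pairs of a unit and a period, and $S_e$ has ones at $(i,j)$ and $(j,i)$ and zeros elsewhere. The variances $v_e=v_{ij}$ are at most $C/n$, and $\E\xi_e^4\le C/n^2$. Let $\cR_e$ be $\cR$ with $\xi_e$ set to zero, and let $|x|_e:=\|S_ex\|$. Then $\sum_e|x|_e^2\le n\|x\|^2$, and the resolvent identity gives
\begin{align}
\cR&=\cR_e+\xi_e\cR_eS_e\cR_e+\xi_e^2\cR_eS_e\cR S_e\cR_e, \label{exp}\\
|(\cR-\cR_e)x|_e&\le|\xi_e|\min(|\cR x|_e,|\cR_ex|_e). \label{cmp}
\end{align}
The event $\{|\xi_e|\le Cn^{-1/2}\}$ has probability at least $1/2$ and is independent of $\cR_e$. Restricting the expectation of a non-negative function of $\cR_e$ to this event therefore loses at most a factor of two. On the event, \eqref{cmp} yields $|\cR_ex|_e\le C|\cR x|_e$ and
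\[
|x'\cR_eS_e\cR_ey|\le|x'\cR S_e\cR y|+Cn^{-1/2}|\cR x|_e|\cR y|_e .
\]
By the Efron--Stein inequality and \eqref{exp},
\begin{align*}
\Var(x'\cR y)&\le C\sum_e\E\Big[\frac{|x'\cR_eS_e\cR_ey|^2}{n}+\frac{|\cR_ex|_e^2|\cR_ey|_e^2}{n^2}\Big]\\
&\le C\,\E\sum_e\Big[\frac{|x'\cR S_e\cR y|^2}{n}+\frac{|\cR x|_e^2|\cR y|_e^2}{n^2}\Big]\le\frac Cn .
\end{align*}
The last step uses $\sum_e|x'\cR S_e\cR y|^2\le2\|\cR x\|^2\|\cR y\|^2$.

For the mean, \eqref{exp} and \eqref{cmp} give
\[
\E\,\xi_ex'S_e\cR y=v_e\,\E\,x'S_e\cR S_e\cR y+O\big(n^{-3/2}|x|_e\,\E|\cR_ey|_e\big).
\]
The remainders sum to $O(n^{-1/2})$, because $\sum_e|x|_e\E|\cR_ey|_e\le C\,\E\sum_e|x|_e|\cR y|_e\le Cn$. The matrix $\sum_ev_eS_e\cR S_e$ has diagonal entries $\sum_jv_{ij}\cR_{jj}$. Its off-diagonal part has Frobenius norm at most $C\|\cR\|_2/n\le Cn^{-1/2}$. As $D$ is diagonal with $D_{ii}=\sum_jv_{ij}\le1$, equation \eqref{res} becomes
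\[
z\,\E x'\cR y-x'y=\E\sum_ix_i(\cR y)_i\sum_jv_{ij}(\cR_{jj}-1/z)+O(n^{-1/2}).
\]
Let $m$ be the supremum over unit vectors $x,y$ of the $L^2$ norm of $x'\cR y-x'y/z$. By Cauchy--Schwarz, the expectation on the right is at most $2m/3$ in modulus. With $|z|\ge2$ and the variance bound, we get $m\le m/3+Cn^{-1/2}$, which proves the claim.

\# \underline{Gaussian entries.} Write $H=\sum_a\xi_aS_a$, with independent standard normal $\xi_a$ and real symmetric $S_a$. Then $D=\sum_aS_a^2$. The covariance bound gives $\sum_a|\Tr(S_aA)|^2\le C\|A\|_2^2/n$ for all $A$. Equivalently, the matrix with entries $\Tr(S_aS_{a'})$ has norm at most $C/n$. The Gaussian Poincar\'e inequality now yields
\begin{align}
\Var\Tr(\cR A)\le\E\sum_a|\Tr(S_a\cR A\cR)|^2\le C\|A\|_2^2/n . \label{poin}
\end{align}
In particular, $\Var(x'\cR y)\le C/n$. Let $\mathcal S(A):=\sum_aS_aAS_a$, so that $\|\mathcal S(A)\|\le\|A\|$. Gaussian integration by parts in \eqref{res} gives
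\[
z\,\E\cR-I=\mathcal S(\E\cR-I/z)\,\E\cR+\E[\mathcal S(\cR-\E\cR)\cR].
\]
The $j$th entry of $x'\mathcal S(\cR-\E\cR)$ is $\Tr[(\cR-\E\cR)A_j]$, where $A_j:=\sum_aS_a\mathbf e_jx'S_a$ and $\mathbf e_j$ is the $j$th coordinate vector. Moreover,
\[
\sum_j\|A_j\|_2^2=\sum_{a,a'}\Tr(S_aS_{a'})\,x'S_aS_{a'}x\le C\,x'Dx/n .
\]
By \eqref{poin}, $\E[\mathcal S(\cR-\E\cR)\cR]$ has norm at most $C/n$. Hence $\|\E\cR-I/z\|\le\frac13\|\E\cR-I/z\|+C/n$, which completes the proof.
\end{proof}

\begin{proof}[\bf Proof of Lemma~\ref{lem:noise}]
\# \underline{Step 1: the error in $\widehat D$.} We have $\|E\|=O_P(\sqrt n)$. In case (a) this is the bound of Lata{\l}a (2005) for independent centered entries with bounded fourth moments. In case (b), $E$ is a standard Gaussian matrix times a matrix of bounded norm.

For large $n$, the rank of $\beta_0\cdot X+\Gamma_0$ is at most $q$. Thus $\|\widehat E\|\le\|E\|$, and $\widehat E-E$ has rank at most $2q$, so $\|\widehat E-E\|_1\le4q\|E\|$. Replacing $\widehat E$ by $E$ therefore changes each $\widehat\gamma_j$, $j\le q$, by at most $Cq\|E\|^2/n^2$. The sample autocovariances of $E$ are unbiased, with variances at most $C/n^2$. Also $\sum_{j>q}|\gamma_j|\le C_0/q^2$. The norm of a Toeplitz matrix is at most the sum of the moduli of its coefficients, so
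\[
\|\widehat D-D\|=n\cdot O_P(q^2/n+q^{-2})=O_P(\sqrt n).
\]
Since $n/C\le\|D\|\le Cn$, the claim on $\tau$ follows.

\# \underline{Step 2: the error in the resolvent.} Let $\bar Q$ be an orthonormal basis for the columns of $Q$ and $\cH(\Gamma_0)$. It is non-random and has at most $p+2R$ columns. Put $g(z):=\bar Q'\cR(z)\bar Q$ and $\tau_0:=\|D\|^{1/2}$. Wpa1, $\mathbb D$ lies inside the region $\{\operatorname{Im}z\ge2\tau_0,\ |z|\le7\tau_0\}$, at distance at least $\tau_0/2$ from its boundary. Cauchy's formula on that boundary and Lemma~\ref{lem:iso} give $\sup_{\mathbb D}\|g(z)-I/z\|=O_P(1/n)$. In particular, $\|g^{-1}\|\le2|z|$ on $\mathbb D$ wpa1.

For each $\beta$ we can write $\cH(\Gamma_0-(\beta-\beta_0)\cdot X)=\bar Q\Lambda\bar Q'$ with $\Lambda$ real symmetric. Let $\widehat g:=\bar Q'[z+D/z-\cH(Y-\beta\cdot X)]^{-1}\bar Q$. The resolvent identity reads $\widehat g=g(I+\Lambda\widehat g)$. It implies
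\[
\widehat g-(z-\Lambda)^{-1}=(z-\Lambda)^{-1}(zg-I)\,g^{-1}\widehat g .
\]
Both $(z-\Lambda)^{-1}$ and $\widehat g$ have norm at most $C/\tau$. The right side is therefore at most $C\|g-I/z\|$ in norm, whatever $\Lambda$ is. Replacing $D$ by $\widehat D$ changes $\widehat g$ by at most $C\|\widehat D-D\|/\tau^3$. We conclude that
\begin{align}
\kappa^*=O_P\big(1+\|\widehat D-D\|/\sqrt n\big), \label{kappa}
\end{align}
and Step 1 finishes the proof.
\end{proof}

\subsection{Proofs for Section~\ref{sec:upper}}

In the proof of Proposition~\ref{prop} we divide all matrices and $z$ by $\tau$, so that $\tau=1$. We write $\Delta=UBV'$, $\delta:=\|B\|$ and $A:=\Gamma_0-\Delta$. Assumption~\ref{ass:X} gives $s_k(B)\ge\delta/C_0^2$. We use orthonormal coordinates on $\R^{N+T}$ whose first $p$ vectors are the columns of $Q$. Block subscripts $1$ and $2$ refer to these $p$ coordinates and to the remaining ones.

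\begin{lemma}\label{lem:extra}
Let $\Gamma_0$ and $\Gamma$ have rank at most $R$, let \eqref{close} hold, and let $J=\Jnc$. For every $0<y_0\le\min(\delta,1/4)$ there is $y\in[y_0,2y_0]$ such that
\[
y\,\|G_A(\ii y)-G_\Gamma(\ii y)\|\le C\varepsilon y_0^{-J}.
\]
\end{lemma}

\begin{proof}[\bf Proof]
The left side never exceeds $2$. We may thus assume that $\varepsilon y_0^{-J}$ is smaller than a suitable constant.

\# \underline{Step 1: reduction to bounded matrices.} For real symmetric $H$ let $H^\flat:=H(I+\ii H)^{-1}$. Then $\|H^\flat\|\le1$, and
\begin{align}
H^\flat-\widetilde H^\flat=(I+\ii H)^{-1}(H-\widetilde H)(I+\ii\widetilde H)^{-1}. \label{flat}
\end{align}
Put $Z_0:=\cH(A)^\flat$, $Z_1:=\cH(\Gamma)^\flat$ and $\Xi:=(-\cH(B))^\flat$. By \eqref{flat}, both $Z_1$ and $Z:=Z_0-Q\Xi Q'$ have rank at most $2R$. With $\bar\delta:=\min(\delta,1)$ we have $\|\Xi\|\le\bar\delta$ and $s_{2k}(\Xi)\ge\bar\delta/C$. Raise the last $p-2k$ singular values of $\Xi$ to $\bar\delta$. This gives a matrix $\Omega$ with
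\[
\rank(\Omega-\Xi)\le p-2k,\qquad\|\Omega\|\le\bar\delta,\qquad\|\Omega^{-1}\|\le C/\bar\delta .
\]

Let $\zeta:=z/(1+\ii z)$, so that $1/\zeta=1/z+\ii$ and the boundary of $\mathbb D$ becomes the circle $|\zeta|=4$. Define $\Phi_j(\zeta):=Q'(\zeta-Z_j)^{-1}Q$. Direct calculation gives
\begin{align}
\Phi_0=(1+\ii z)[(1+\ii z)G_A-\ii],\qquad\Phi_1=(1+\ii z)[(1+\ii z)G_\Gamma-\ii]. \label{Phi}
\end{align}
On the circle we have $|1+\ii z|\le1/3$. There we also have $\|\Phi_j^{-1}\|\le6$, because $\|Z_j\|\le1$. The rational function $e:=\Phi_0^{-1}-\Phi_1^{-1}$ thus satisfies $\|e\|\le4\varepsilon$ on the circle. Since $\varepsilon/\bar\delta\le\varepsilon y_0^{-J}$ is small, $e+\Omega$ is invertible there, and
\begin{align}
F:=(e+\Omega)^{-1}e\quad\text{satisfies}\quad\|F(\zeta)\|\le C\varepsilon/\bar\delta\ \text{ for }|\zeta|=4. \label{F}
\end{align}

\# \underline{Step 2: the degree of $F$.} By block inversion, $\Phi_j^{-1}=\zeta-Z_{j,11}-Z_{j,12}(\zeta-Z_{j,22})^{-1}Z_{j,21}$. Hence $e+\Omega$ is the Schur complement, onto the first block, of
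\[
\mathcal L(\zeta):=\begin{pmatrix}Z_{1,11}-Z_{11}+\Omega-\Xi&Z_{1,12}&-Z_{12}\\ Z_{1,21}&Z_{1,22}-\zeta&0\\ -Z_{21}&0&-Z_{22}+\zeta\end{pmatrix}.
\]
Let $p+h$ be the dimension of this matrix. The coefficient of $\zeta$ has rank $h$. The matrix $\mathcal L(0)$ is a sum of copies of $Z_1$, $-Z$ and $\Omega-\Xi$ padded with zeros, so its rank is at most $4R+p-2k$.

Expand a minor of $\mathcal L(\zeta)$ multilinearly in its columns. A non-zero term takes at most $4R+p-2k$ columns from $\mathcal L(0)$, and at most $h$ columns from the part that is linear in $\zeta$. Therefore $\det\mathcal L$ contains only powers $\zeta^j$ with
\[
h-(4R-2k)\le j\le h .
\]
In the cofactors, the lower limit is smaller by one.

If $k>2R$, then $\det\mathcal L$ vanishes identically. This contradicts the invertibility of $e+\Omega$, so $\varepsilon y_0^{-J}$ cannot be small and the lemma holds. If $k\le2R$, then $4R-2k+1=J-1$. The matrix $(e+\Omega)^{-1}$ is a block of $\mathcal L^{-1}$, and $F=I-(e+\Omega)^{-1}\Omega$. Cramer's rule thus gives $F=\Pi/\chi$, with a matrix polynomial $\Pi$ and a non-zero scalar polynomial $\chi$, both of degree at most $J-1$.

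\# \underline{Step 3: extrapolation.} Normalize $\chi$ so that $\max_{|\zeta|=4}|\chi|=1$. By \eqref{F} and the maximum principle, $\|\Pi(\zeta)\|\le C\varepsilon/\bar\delta$ for $|\zeta|\le4$.

As $z=\ii y$ ranges over $y\in[y_0,2y_0]$, the point $\zeta=\ii y/(1-y)$ traces a segment of length at least $y_0$ in the unit disk. Lagrange interpolation at $J$ equally spaced points of the segment shows that $|\chi|\ge y_0^{J-1}/C$ at one of them. Moving this point slightly if necessary, we may assume that it is not a pole of any of the functions above. At this point,
\[
\|F\|\le C\varepsilon y_0^{1-J}/\bar\delta\le1/2,\qquad\|e\|=\|\Omega F(I-F)^{-1}\|\le C\varepsilon y_0^{1-J}.
\]
By \eqref{Phi}, $\|\Phi_j\|\le2/y$ and $\|G_A-G_\Gamma\|\le4\|\Phi_0-\Phi_1\|$. Since $\Phi_1-\Phi_0=\Phi_0e\Phi_1$, the claim follows.
\end{proof}

\begin{proof}[\bf Proof of Proposition~\ref{prop}(i)]
For a matrix $Z=\lambda f'$ put $a_Z:=U'\M_\lambda U$, $b_Z:=V'\M_fV$ and
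\begin{align*}
\phi(Z)&:=\|\M_\lambda\Delta\M_f\|_1-\|\P_\lambda\Delta\P_f\|_1\\
&\phantom{:}=\|a_Z^{1/2}Bb_Z^{1/2}\|_1-\|(I-a_Z)^{1/2}B(I-b_Z)^{1/2}\|_1 .
\end{align*}
By assumption, $\phi(\Gamma_0)\ge c\delta/C_0$ and $\phi(\Gamma)\ge0$. We use two properties of $\phi$. The first is
\begin{align}
\|Z\pm\Delta\|_1\ge\|Z\|_1+\phi(Z). \label{pinch}
\end{align}
As in Moon and Weidner (2026), it follows from $\|S\|_1\ge\|\P_\lambda S\P_f\|_1+\|\M_\lambda S\M_f\|_1$ and the triangle inequality. The second is that, for $\nu\ge0$,
\begin{align}
a_Z\succeq a_\Gamma-\nu I\ \text{ and }\ b_Z\succeq b_\Gamma-\nu I\quad\text{imply}\quad\phi(Z)\ge\phi(\Gamma)-4p\delta\sqrt\nu . \label{mono}
\end{align}
To see this, let $\widetilde a\preceq a+\nu I$, with $a$ and $\widetilde a$ positive semi-definite. For every $S$ we have
\[
\|\widetilde a^{1/2}S\|_1\le\|(a+\nu I)^{1/2}S\|_1\le\|a^{1/2}S\|_1+\sqrt\nu\|S\|_1 .
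\]
Apply this to each of the four square roots in $\phi$, and use $\|B\|_1\le p\delta$.

Now let $\delta>0$, and fix constants $\ell\ge1$ and $0<\eta\le1/4$, to be chosen below. Take $y$ from Lemma~\ref{lem:extra} with $y_0=\eta\min(\delta,1)$, and put $\omega:=y\|G_A(\ii y)-G_\Gamma(\ii y)\|$. The upper left block of $\ii y\,G_A(\ii y)$ is $y^2U'(y^2+AA')^{-1}U$. Let $A_+$ be the part of the singular value decomposition of $A$ with singular values above $\ell y$. Then
\begin{align*}
a_\Gamma&\preceq y^2U'(y^2+\Gamma\Gamma')^{-1}U\\
&\preceq y^2U'(y^2+AA')^{-1}U+\omega I\ \preceq\ a_{A_+}+(\omega+\ell^{-2})I .
\end{align*}
The lower right block gives the same inequality for $b_\Gamma$. By \eqref{mono}, $\phi(A_+)\ge-4p\delta\sqrt{\omega+\ell^{-2}}$. Also $\|A-A_+\|_1\le(R+p)\ell y\le2(R+p)\ell\eta\delta$. We apply \eqref{pinch} first at $A_+$ and then at $\Gamma_0$:
\begin{align*}
\|\Gamma_0\|_1=\|A+\Delta\|_1&\ge\|A\|_1+\phi(A_+)-2\|A-A_+\|_1\\
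&\ge\|\Gamma_0\|_1+\phi(\Gamma_0)+\phi(A_+)-2\|A-A_+\|_1 .
\end{align*}
Dividing by $\delta$, we obtain
\[
c/C_0\le4p\sqrt{\omega+\ell^{-2}}+4(R+p)\ell\eta .
\]
Choose $\ell$ large and then $\eta$ small. This forces $\omega\ge1/C$. Lemma~\ref{lem:extra} then gives $\min(\delta,1)^J\le C\varepsilon$. For small $\varepsilon_0$ this is the claim.
\end{proof}

\begin{proof}[\bf Proof of Proposition~\ref{prop}(ii)]
\# \underline{Step 1: moments.} Write $H:=\cH(\Gamma)=\Lambda\Theta\Lambda'$, where $\Lambda$ has orthonormal columns and $\Theta$ is invertible. Overlap gives $\|\Lambda_1\|\le\rho$, and hence $\Lambda_2'\Lambda_2\succeq(1-\rho^2)I$. Thus $\Lambda_1=Z'\Lambda_2$ for a matrix $Z$ with $\|Z\|\le\rho/\sqrt{1-\rho^2}$. It follows that
\[
H_{12}=Z'H_{22},\qquad H_{11}=Z'H_{22}Z,\qquad s_j(H_{22})\ge(1-\rho^2)s_j(H).
\]
Let $(\theta_j,x_j)$ be the eigenpairs of $H_{22}$ with $\theta_j\ne0$. Put $t_j:=\theta_j/(1+\ii\theta_j)$, $g_j:=Z'x_j$ and $w:=1/z+\ii$. Block inversion gives $G_\Gamma^{-1}=z-W_\Gamma$, where
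\[
W_\Gamma=Z'H_{22}(I-H_{22}/z)^{-1}Z=\sum_j\frac{t_j}{1-wt_j}\,g_jg_j' .
\]
On $\mathbb D$ we have $|w|\le1/4$, and $|t_j|\le1$, so $\|G_\Gamma^{-1}\|\le C$. For small $\varepsilon_0$, \eqref{close} then implies $\|G_A^{-1}-G_\Gamma^{-1}\|\le C\varepsilon$ on $\mathbb D$.

In the same way, $G_A^{-1}=z-W_{\Gamma_0}+\cH(B)$. Pool the terms of $W_{\Gamma_0}$, with weights $c_j=1$, and those of $W_\Gamma$, with weights $c_j=-1$. There are at most $4R$ of them. Define $m_l:=\sum_jc_jt_j^lg_jg_j'$. Then
\[
G_A^{-1}-G_\Gamma^{-1}=\cH(B)-\sum_{l\ge1}w^{l-1}m_l ,
\]
and Cauchy's estimates give
\begin{align}
\|m_1-\cH(B)\|\le C\varepsilon,\qquad\|m_l\|\le C\varepsilon\quad(2\le l\le J+4R). \label{mom}
\end{align}

\# \underline{Step 2: removing the factors that are not weak.} Since $\tau\le C\sqrt n$, there is a constant $b'>0$ such that at most $4R_w$ of the $t_j$ have modulus below $b'$. The polynomial $\chi(t):=\prod_{j:|t_j|\ge b'}(1-t/t_j)$ has bounded coefficients, degree at most $4R$, and $\chi(0)=1$. Replace each $c_j$ by $c_j\chi(t_j)$. This adds to $m_l$ a bounded combination of $m_{l+1},\dots,m_{l+4R}$, so \eqref{mom} still holds for $l\le J$. The new weights are bounded, and at most $4R_w$ of them are non-zero.

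\# \underline{Step 3: a rank argument.} Let $y:=\varepsilon^{1/J}\le1$. For every integer $l$, let $m_l^+$ be the part of the sum $m_l$ with $|t_j|>y$. Consider the matrix $\mathcal T$ with $J\times J$ blocks
\[
\mathcal T_{l,l'}:=y^{l-l'}m^+_{1+l'-l}=\sum_{j:|t_j|>y}c_jt_j\,\big[(y/t_j)^lg_j\big]\big[(t_j/y)^{l'}g_j\big]' .
\]
Its rank is at most $4R_w$.

For $l\ge1$ we have $\|m_l^+-m_l\|\le Cy^l$. By \eqref{mom} and $\varepsilon=y^J$, the diagonal blocks are within $Cy$ of $\cH(B)$, and the blocks with $l'>l$ have norm at most $Cy$. The blocks with $l'<l$ also have norm at most $Cy$, because $|t_j|(y/|t_j|)^{l-l'}\le y$. Thus $\|\mathcal T-I_J\otimes\cH(B)\|\le Cy$.

The singular value of index $2kJ$ of $I_J\otimes\cH(B)$ is $s_k(B)$. Since $2kJ>4R_w$, the corresponding singular value of $\mathcal T$ is zero. Hence $\delta\le C_0^2s_k(B)\le Cy$.
\end{proof}

\begin{proof}[\bf Proof of Theorems~\ref{th:nc} and~\ref{th:ov}]
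We return to the original scale. Suppose that $\Gamma\in\cG$ and $L(\beta,\Gamma)\le\kappa$. By the triangle inequality, \eqref{close} holds with $\Delta=(\beta-\beta_0)\cdot X$ and $\varepsilon=(\kappa+\kappa^*)/\tau$. Assumption~\ref{ass:X} gives $\|\Delta\|\ge n\|\beta-\beta_0\|/C$. If $\tau$ is of order $\sqrt n$ and $\varepsilon\le\varepsilon_0$, Proposition~\ref{prop} therefore yields
\begin{align}
\|\beta-\beta_0\|\le C(\kappa+\kappa^*)^{1/J}r_n(J). \label{master}
\end{align}
The true parameter is feasible, and $L(\beta_0,\Gamma_0)\le\kappa^*$. So \eqref{master} applies to $\widehat\beta$ with $\kappa=\kappa^*+1$, and Lemma~\ref{lem:noise} completes the proof.
\end{proof}

\subsection{Proofs for Section~\ref{sec:lower}}

The next lemma is a form of the inequality of Abbe and Boix-Adser\`a (2020) and Polyanskiy and Wu (2020). We include a short proof.

\begin{lemma}\label{lem:perc}
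Consider a finite multigraph with a distinguished node $0$. Let $\sigma_0=1$, and let the other nodes carry independent uniform signs $\sigma_i$. For each edge $e=\{i,j\}$ we observe $Y_e=a_e\sigma_i\sigma_j+\xi_e$, with independent standard normal $\xi_e$. For distinct nodes $u$ and $v$,
\[
\E\big[\E(\sigma_u\sigma_v\mid Y)^2\big]\le\sum_{\text{\rm self-avoiding paths from $u$ to $v$}}\ \ \prod_{e\text{ \rm on the path}}a_e^2 .
\]
\end{lemma}

\begin{proof}[\bf Proof]
Fix an edge $e=\{i,j\}$, and condition on all other observations. Let $\sigma:=\sigma_i\sigma_j$ and $\pi:=\Pr(\sigma=1)$, and let $f_\pm$ be the ${\cal N}(\pm a_e,1)$ densities. By Cauchy--Schwarz, $\pi f_++(1-\pi)f_-\ge\pi(1-\pi)(\sqrt{f_+}+\sqrt{f_-})^2$. Hence
\begin{align*}
\Var\E(\sigma\mid Y_e)&=4\pi^2(1-\pi)^2\int\frac{(f_+-f_-)^2}{\pi f_++(1-\pi)f_-}\\
&\le\Var(\sigma)\int(\sqrt{f_+}-\sqrt{f_-})^2\ \le\ a_e^2\Var(\sigma).
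\end{align*}
The conditional mean of $\sigma_u\sigma_v$ given $\sigma$ is affine in $\sigma$. The left side of the lemma therefore cannot decrease if we replace $Y_e$ by an observation that reveals $\sigma$ with probability $\min(1,a_e^2)$ and reveals nothing otherwise.

Do this for each edge in turn. In the resulting experiment, the squared conditional mean is one if the revealed edges connect $u$ to $v$, and zero otherwise. A union bound over paths finishes the proof.
\end{proof}

We build the two hypotheses from small matrices. A \emph{template} is a matrix of size $(p_1+h)\times(p_2+h)$, with $h$ and the entries bounded. Its first $p_1$ rows and first $p_2$ columns are called visible, and the others hidden. Given two templates, join a row $x$ to a column $y$ if either template has a non-zero entry at $(x,y)$. The \emph{depth} $d(x)$ of a row or column is its distance from the visible rows and columns in this graph.

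\begin{lemma}\label{lem:template}
Let $J\ge2$, and let the templates $A^0$ and $A^1$ differ only at entries $(x,y)$ with $d(x)+d(y)\ge J-1$. There are random matrices $\mathcal U$ and $\mathcal V$ with orthonormal columns, whose leading columns are $U$ and $V$, with the following property. If $\eta>0$ is small and $\theta:=\eta\,n^{(J-1)/(2J)}$, then the laws of $\theta\,\mathcal UA^0\mathcal V'+E$ and $\theta\,\mathcal UA^1\mathcal V'+E$ are within total variation distance $1/2$ for all large $n$.
\end{lemma}

\begin{proof}[\bf Proof]
By rotation invariance of $E$, we may take the columns of $U$ and $V$ to be coordinate vectors. Let $m:=\lfloor(\min(N,T)-p)/h\rfloor$. Give each hidden row its own group of $m$ further units, and each hidden column its own group of $m$ further periods. The corresponding column of $\mathcal U$ or $\mathcal V$ has independent entries $\pm m^{-1/2}$ on that group, and zeros elsewhere.

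We are then in the setting of Lemma~\ref{lem:perc}. The nodes are the units and periods in these groups, and all visible rows and columns are merged into node $0$. Edges between hidden nodes have $a_e^2\le C\theta^2/m^2$, and edges to node $0$ have $a_e^2\le C\theta^2/m$. Cells whose row and column are both visible carry no information on the signs.

The sum of $a_e^2$ over the edges at any hidden node is at most $\nu:=C\theta^2/m$, and $\nu\to0$. The paths from a hidden node of depth $d$ to node $0$ thus have total weight at most $\sum_{l\ge d}\nu^l\le2\nu^d$. The paths between two given hidden nodes that avoid node $0$ have total weight at most $C\nu/m$.

Let $A^*$ agree with $A^0$ and $A^1$ where these coincide, and be zero elsewhere. Write $P^0$, $P^1$ and $P^*$ for the three laws. We bound the Kullback--Leibler divergence of $P^0$ from $P^*$ by the chain rule. First reveal the cells of the data on which the templates $A^0$ and $A^*$ agree. These have the same joint law under $P^0$ and $P^*$. Then reveal the other cells one at a time.

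Under $P^*$, such a cell $e=\{i,j\}$ is conditionally standard normal. Under $P^0$, it is a mixture of the laws ${\cal N}(\pm a_e,1)$ in which the sign has mean $\mu_e:=\E(\sigma_i\sigma_j\mid\text{earlier cells})$. The conditional chi-squared divergence equals
\[
\cosh(a_e^2)-1+\mu_e^2\sinh(a_e^2)\le a_e^4+2a_e^2\mu_e^2 ,
\]
and it bounds the conditional Kullback--Leibler divergence.

Consider an entry $(x,y)$ at which $A^0$ and $A^*$ differ. If $x$ and $y$ are both hidden, Lemma~\ref{lem:perc} gives $\E\mu_e^2\le C\nu/m+4\nu^{d(x)+d(y)}$. The $m^2$ cells of this entry then contribute at most $C(\nu^2+\theta^2\nu^{J-1})$. If one of $x$ and $y$ is visible, then $d(x)+d(y)=1$, so $J=2$. In that case $\E\mu_e^2\le2\nu$, and the $m$ cells contribute at most $C\theta^2\nu$.

The divergence is therefore at most $C(\nu^2+\theta^2\nu^{J-1})\le o(1)+C\eta^{2J}$. The same bound holds for $P^1$. Pinsker's inequality and the triangle inequality give the result.
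\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{th:lower}]
If $J=1$, take $\Gamma_0=0$ and two values of $\beta_0$ at distance $\eta/\sqrt{NT}$. For small $\eta$, the two normal laws are within total variation distance $1/2$, which gives the claim.

Now let $J\ge2$. Choose a unit vector $\alpha$ with $\rank(\alpha\cdot B)=k$. Choose the bases $U$ and $V$ so that $S:=\alpha\cdot B=\sum_{j\le k}s_ju_jv_j'$, where $u_j$ and $v_j$ are coordinate vectors. In this proof, $s_j$ and $\bar s$ denote the values at the given sample size. We pad $S$ with zeros to the size of a template.

We construct templates $\bar\Gamma^0$ and $\bar\Gamma^1$ such that $A^0:=\bar\Gamma^0$ and $A^1:=\bar\Gamma^1+S$ satisfy the condition of Lemma~\ref{lem:template}. The two hypotheses are
\[
(\beta_0,\Gamma_0)=\big(0,\ \theta\,\mathcal U\bar\Gamma^0\mathcal V'\big)\qquad\text{and}\qquad(\beta_0,\Gamma_0)=\big(\theta\alpha/\sqrt{NT},\ \theta\,\mathcal U\bar\Gamma^1\mathcal V'\big).
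\]
The rank, margin and overlap of $\Gamma_0$ are those of its template, for every realization of $\mathcal U$ and $\mathcal V$. The two coefficients differ by at least $\eta\,r_n(J)$. Le Cam's two-point argument then gives the lower bound, with $\eta/2$ in place of $\eta$.

\# \underline{Part (i).} Let $d:=2R+1-k\ge1$, so that $J=2d$. Take a path $x_0,x_1,\ldots,x_d$, where $x_0$ is the visible row $u_1$ and the others are alternately hidden columns and hidden rows. Fix a large constant $\gamma$. Let $\Pi_l$ have the entry $s_1\gamma^j$ on the edge $\{x_{j-1},x_j\}$ for each $1\le j\le l$, and zeros elsewhere. Let $l_0$ be the even element of $\{d-1,d\}$ and $l_1$ the odd one. Set
\[
\bar\Gamma^0:=\Pi_{l_0}+\sum_{j\text{ even}}s_ju_jv_j',\qquad\bar\Gamma^1:=\Pi_{l_1}-\sum_{j\text{ odd}}s_ju_jv_j' .
\]
The templates $A^0$ and $A^1$ differ only on the edge $\{x_{d-1},x_d\}$, whose depths add up to $2d-1=J-1$. The ranks of $\bar\Gamma^0$ and $\bar\Gamma^1$ are $l_0/2+\lfloor k/2\rfloor$ and $(l_1+1)/2+\lfloor(k-1)/2\rfloor$. Both equal $R$, for either parity of $k$.

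It remains to compute the margins. Both matrices are block diagonal, with one block that contains $u_1$, $v_1$ and the path. In $\bar\Gamma^0$, this block has the left null vector with entries $1,-\gamma^{-1},\gamma^{-2},\ldots$ on $x_0,x_2,x_4,\ldots$, and its column $v_1$ is zero. Hence $\|\M_\lambda u_1\|^2\ge1-\gamma^{-2}$ and $\P_fv_1=0$. Each odd $j\ge3$ contributes $s_j$ to the margin, and each even $j$ contributes $-s_j$. The margin of $\bar\Gamma^0$ is therefore at least
\[
s_1\sqrt{1-\gamma^{-2}}-\bar s .
\]

In $\bar\Gamma^1$, the block has full row rank. It has the right null vector with entries $1,\gamma^{-1},-\gamma^{-2},\ldots$ on $v_1,x_1,x_3,\ldots$. Hence $\M_\lambda u_1=0$ and $\|\P_fv_1\|\le1/\gamma$. The contributions of the indices $j\ge2$ change sign, so the margin of $\bar\Gamma^1$ is at least
\[
\bar s-s_1/\gamma .
\]
For large $\gamma$ and large $n$, both margins exceed $c$.

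\# \underline{Part (ii).} Let $m:=J-1=\lfloor2R_w/k\rfloor$ and $l:=\lceil m/2\rceil$. Let $T^+$ be the $l\times l$ tridiagonal matrix with $2$ on the diagonal and $-1$ next to it. If $m$ is even, obtain $T^-$ from $T^+$ by changing the last diagonal entry to $1$. If $m$ is odd, obtain $T^-$ by deleting the last row and column.

Let $t^\pm$ be the $(1,1)$ entry of $(T^\pm)^{-1}$. Then $t^+=l/(l+1)$. We have $t^-=1$ for even $m$, and $t^-=(l-1)/l$ for odd $m$. In both cases $t^+\ne t^-$. For a small constant $\omega>0$ put
\[
Z^\pm:=\begin{pmatrix}\omega^2t^\pm&\omega\mathbf e_1'\\ \omega\mathbf e_1&T^\pm\end{pmatrix},
\]
padded with zeros to a common size, and with $Z^-:=0$ if $m=1$. The first row and column are visible.

The ranks of $Z^+$ and $Z^-$ are $\lceil m/2\rceil$ and $\lfloor m/2\rfloor$. The $j$th hidden row and column have depth $j$. Apart from the visible corner, $Z^+$ and $Z^-$ thus differ only at entries whose depths add up to at least $m$. A unit vector in the column or row space of $Z^\pm$ has a visible coordinate of modulus at most $\omega\|(T^\pm)^{-1}\mathbf e_1\|$. This is below $\rho$ when $\omega$ is small.

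Attach one such pair to each $(u_j,v_j)$, $j\le k$, using disjoint hidden rows and columns. Place $Z^+$ in $\bar\Gamma^0$ and $Z^-$ in $\bar\Gamma^1$ for odd $j$, and do the reverse for even $j$. Multiply the $j$th pair by the real number that makes its corner in $\bar\Gamma^0$ exceed its corner in $\bar\Gamma^1$ by $s_j$. Then $A^0$ and $A^1$ satisfy the condition of Lemma~\ref{lem:template}. Both templates $\bar\Gamma^0$ and $\bar\Gamma^1$ have rank at most $\lceil km/2\rceil\le R_w$, so both hypotheses lie in $\cO(R,R_w,\rho)$.
\end{proof}

\begin{proof}[\bf Proof of Corollary~\ref{cor}]
The first upper bound is Theorem~\ref{th:nc}. Every $\Gamma\in\cO(R,R,\rho)$ satisfies $\mu(\Gamma)\ge(1-2\rho^2)\|B_1\|_1$. Hence $\cO(R,R,\rho)\subset\cG(R,c)$ for small $\rho$ and large $n$, and Theorem~\ref{th:lower}(ii) gives the lower bound. The two bounds coincide for $k\ge2R$. The rest of part (i) is Theorem~\ref{th:lower}(i).

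For part (ii), let $\Gamma\in\cG(R,c)$, and let $x$ be a unit eigenvector of $a:=U'\M_\lambda U$ for its smallest eigenvalue $a_{\min}$. Then
\[
c\le\|a^{1/2}B_1\|_1\le\|(I-xx')B_1\|_1+\|a^{1/2}xx'B_1\|_1\le\sum_{j<k}s_j(B_1)+\sqrt{a_{\min}}\,s_1(B_1).
\]
Thus $a_{\min}=1-\|\P_\lambda U\|^2$ is bounded away from zero for large $n$. The same holds for $f$ and $V$. Hence $\cG(R,c)\subset\cO(R,R,\rho)$ for some $\rho<1$, and Theorem~\ref{th:ov} applies.
\end{proof}

\subsection{Proofs for Section~\ref{sec:impl}}

\begin{proof}[\bf Proof of Corollary~\ref{cor:adapt}]
Wpa1 we have $L(\beta_0,\Gamma_0)\le\kappa^*\le\kappa_n$. On this event, $\beta_0\in\mathcal C(\cG)$ for every class $\cG$ that contains $\Gamma_0$. The selected values of $R$ and $R_w$ therefore do not exceed the true bounds. Since the classes are nested, \eqref{master} with $\kappa=\kappa_n$ gives all three claims.
\end{proof}

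\begin{proof}[\bf Proof of Proposition~\ref{prop:het}]
Let $Z:=\beta_0\cdot X+\Gamma_0$, and let the subscript $-i$ denote deletion of row $i$. For large $n$ we have $\rank Z\le q$, and so
\[
\|Z_{-i}(I-\widehat\P_i)\|\le s_{q+1}(Y_{-i})+\|E\|\le2\|E\| .
\]
Let $h_i\le C_0/n$ be the $i$th diagonal entry of $\P_Z$. The identity $Z=\P_ZZ$ gives $Z_i=w'Z_{-i}$ for a vector $w$ with $\|w\|^2=h_i/(1-h_i)$. Hence $\max_i\|Z_i(I-\widehat\P_i)\|=O_P(1)$.

The row $E_i$ is independent of $\widehat\P_i$. Sub-Gaussian concentration and a union bound give
\[
\max_i\|E_i\widehat\P_i\|^2=O_P(q+\log n),\qquad\max_i\big|\|E_i\|^2-D_{ii}\big|=O_P(\sqrt{n\log n}).
\]
The same arguments apply to the periods. Expanding the square in $\widehat D_{ii}$, we find $\|\widehat D-D\|=O_P(\sqrt{n\log n})$. Lemma~\ref{lem:iso} does not require equal variances, so \eqref{kappa} remains valid and gives $\kappa^*=O_P(\sqrt{\log n})$. The result follows from \eqref{master}.
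\end{proof}

\end{document}
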